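# Random data for the cubic wave equation on compact 3-manifolds: the threshold 1/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burq and Tzvetkov proved that the cubic wave equation on a closed Riemannian 3-manifold is almost surely locally well-posed for randomized data in $H^s\times H^{s-1}$, $s\ge 1/4$. We prove this for $s\ge 1/6$, endpoint included, and show that $1/6$ is optimal. On $S^3$ there are an eigenbasis and a datum of every regularity $s<1/6$ for which the solutions with truncated random data almost surely diverge in arbitrarily short time. On manifolds with boundary we lower the best known exponent from $5/14$ to $2/9$. The random coefficients need only be independent and centered, with bounded variances.

## 1. Introduction

Let $M$ be a smooth compact Riemannian 3-manifold. If $\partial M\neq\emptyset$, we impose Dirichlet or Neumann conditions. We study real solutions of
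$$(\partial_t^2-\Delta)u+u^3=0,\qquad (u,\partial_tu)|_{t=0}=f=(f_1,f_2).\tag{1}$$
Put $P=\sqrt{1-\Delta}$, $\|g\|_{H^r}=\|P^rg\|_{L^2}$ and $\mathcal H^r=H^r\times H^{r-1}$. Let $(e_n)$ be any real orthonormal eigenbasis, with $Pe_n=\mu_ne_n$ and $\mu_1\le\mu_2\le\cdots$. Given independent real random variables $h_1,l_1,h_2,l_2,\dots$, the randomization of $f$ introduced in [9] is
$$f^\omega=\sum_n\big(h_n(\omega)\langle f_1,e_n\rangle e_n,\ l_n(\omega)\langle f_2,e_n\rangle e_n\big).$$
Let $f^\omega_m$ be the sum over $n\le m$, and let $u^{(m)}$ be the global finite-energy solution of (1) with data $f^\omega_m$.

### Previous results

Problem (1) is ill-posed in $\mathcal H^s$ for $0<s<1/2$. Burq and Tzvetkov [9] proved almost sure local well-posedness for data $f^\omega$, $f\in\mathcal H^s$, when $s\ge1/4$ on closed manifolds and when $s\ge8/21$ on manifolds with boundary. Duan, Huang, Li and Yan [13] improved $8/21$ to $5/14$. To my knowledge these are the best results for arbitrary $M$, $(e_n)$ and $f$.

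Lower regularities have been reached for special bases or measures, for which the random free wave has essentially the same regularity in every $L^p$. See [10] for the trigonometric basis of $\mathbb T^3$, [15, 6] for the renormalized equation on $\mathbb T^3$, [12] for a well-chosen basis on $S^3$, and [8] for measures spread evenly over spectral windows. Theorem 2 shows that well-posedness down to $s=0$ does not extend to arbitrary bases and data.

### New results

Let $I=[-1,1]$ and
$$S(t)f=\cos(tP)f_1+\frac{\sin (tP)}{P}f_2,\qquad \mathcal DF(t)=\int_0^t\frac{\sin((t-t')P)}{P}F(t')\,dt'.$$
For integrable $F$, the function $\mathcal DF$ is defined coefficient by coefficient. A *solution* of (1) on an interval $J\ni0$ is a function $u\in L^3(J\times M)$ with $u=S(t)f+\mathcal D(u-u^3)$. This is (1) tested against the eigenfunctions. The *Picard terms* of $f$, indexed by odd positive integers, are
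$$u_1=S(t)f,\qquad u_d=-\mathcal DF_d,\qquad F_d=\sum_{d_1+d_2+d_3=d}u_{d_1}u_{d_2}u_{d_3}.\tag{2}$$
The Bourgain spaces $X^{r,b}$ are recalled in Section 2.

**Theorem 1.** *Let $1/6\le s\le 3/4$ if $\partial M=\emptyset$, and $2/9\le s\le3/4$ otherwise. Let $f\in\mathcal H^s$, and suppose that the $h_n,l_n$ are centered with $\sup_n\mathbb E(h_n^2+l_n^2)<\infty$. There are $b>1/2$, $\delta>0$ and a random time $T_\omega\in(0,1]$ such that the following hold with $J_\omega=[-T_\omega,T_\omega]$.*

1. *Almost surely, the Picard terms $u_1,u_3,\dots,u_{11}$ of $f^\omega$ belong to $L^3(I\times M)$, and (1) with data $f^\omega$ has a unique solution*
$$u\in u_1+u_3+\dots+u_{11}+X^{3/4,b}(J_\omega).$$
*It satisfies $(u,\partial_tu)\in C(J_\omega;\mathcal H^s)$.*
2. *Almost surely, $u^{(m)}\to u$ in $L^3(J_\omega\times M)$ and $(u^{(m)},\partial_tu^{(m)})\to(u,\partial_tu)$ in $C(J_\omega;\mathcal H^s)$. For any real $\chi\in C_c(\mathbb R)$ with $\chi(0)=1$, the solutions with data $\chi(P/\nu)f^\omega$ converge to $u$ in probability in the same norms as $\nu\to\infty$.*
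3. *$\mathbb P(T_\omega<T)\le CT^\delta$. If the $h_n,l_n$ are uniformly subgaussian, then $\mathbb P(T_\omega<T)\le Ce^{-c/T^\delta}$.*

For $s>3/4$ the deterministic theory applies.

**Theorem 2.** *Let $M=S^3$, and let the $h_n$ be identically distributed with $\mathbb P(h_n=0)=0$, for example Gaussian or Bernoulli. There are a real orthonormal eigenbasis and a datum $f=(f_1,0)\in\bigcap_{s<1/6}\mathcal H^s$ such that, almost surely, for every $T>0$,*
$$\lim_{m\to\infty}\ \sup_{0\le t\le T}\Big|\int_{S^3}u^{(m)}(t,x)\,dx\Big|=\infty .$$
*In particular, no subsequence of $(u^{(m)})$ is bounded in $C([0,T];H^r)$, for any $r\in\mathbb R$.*

Convergence under frequency truncation is part of the standard notion of probabilistic well-posedness [16]. Thus $s\ge1/6$ is exactly the range in which it holds for all closed 3-manifolds, all eigenbases and all data.

| | Previously | Here |
|---|---|---|
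| $\partial M=\emptyset$ | $s\ge1/4$, four moments [9] | $s\ge1/6$, two moments; the exponent is optimal |
| $\partial M\ne\emptyset$ | $s\ge5/14$, six moments [13] | $s\ge2/9$, two moments |

The sufficiency of finite variance was conjectured in [18] on the basis of numerical experiments in a periodic setting. I do not know whether $2/9$ is optimal. The polynomial rate in part 3 is weaker than the rate obtained in [9, 13] under their stronger hypotheses.

### Method

In the range of Theorem 1 the free wave need not lie in $L^4$, so the argument of [9] does not apply. We first bound all Picard terms deterministically, in spaces that are $\ell^1$ over spectral clusters and time frequencies (Section 3). Our data are only $\ell^2$. However, the $\ell^1$ spaces embed in a 2-smooth Banach space $Y$, built from Schatten norms, which is still strong enough to solve the equation for the remainder (Section 4). In a 2-smooth space, independence turns bounds on individual coefficients into convergence for $\ell^2$ data (Section 5). Theorem 2 comes from a resonance between beams of degrees $N$ and $2N$, which produces a force at frequency zero.

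Several ideas are borrowed. Higher order expansions were used for random data in [3, 15]. Treating multiplication by a random function as a random operator goes back to Bourgain [5]; see also [11]. The use of bilinear cluster estimates in Bourgain spaces, and of highest weight harmonics as a source of instability, is due to Burq, Gérard and Tzvetkov; see [7] and its references. Ill-posedness by transfer from high to low frequencies appears in [2], and the superposition of widely separated scales in [9, 21].

## 2. Preliminaries

Set
$$\beta=\tfrac12\ \text{ if }\partial M=\emptyset,\qquad \beta=\tfrac23\ \text{ otherwise}.$$
The hypothesis of Theorem 1 is then $\beta/3\le s\le3/4$.

For integers $k\ge1$, let $\Pi_k=\mathbf 1_{[k,k+1)}(P)$ and let $E_k$ be its range. For $N\in\{1,2,4,\dots\}$, let $Q_N=\mathbf 1_{[N,2N)}(P)$. By Weyl's law, $Q_N$ has rank $O(N^3)$. Put $P_0=\sum_kk\Pi_k$.

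### Cluster estimates

We use the following known estimates. For $g\in E_k$, $g'\in E_j$ and $\varepsilon>0$,
$$\|g\|_{3}\lesssim k^{\beta/3}\|g\|_2,\qquad\|g\|_{4}\lesssim k^{\beta/2}\|g\|_2,\qquad\|g\|_\infty\lesssim k\|g\|_2,\tag{3}$$
$$\|gg'\|_2\lesssim_\varepsilon\min(j,k)^{\beta+\varepsilon}\|g\|_2\|g'\|_2.\tag{4}$$
On closed manifolds, (3) is due to Sogge [20] and (4) to Burq, Gérard and Tzvetkov [7]. With boundary, (3) follows by interpolation from the bound $\|g\|_q\lesssim k^{1-3/q}\|g\|_2$, $5\le q\le\infty$, of Smith and Sogge [19], and (4) follows from [4, Theorem 1.1].

Write $k_{(1)}\ge\dots\ge k_{(4)}$ for the decreasing rearrangement of $k_1,\dots,k_4\ge1$. Suppose that $r_1,\dots,r_4\ge\varepsilon$, that any three of them have sum at least $\beta+\varepsilon$, and that $\sum r_i\ge2\beta+\varepsilon$. Then
$$(k_{(3)}k_{(4)})^\beta\le k_{(1)}^{-\varepsilon}\prod_{i=1}^4k_i^{r_i}.\tag{5}$$
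Indeed, after relabeling so that $k_1\ge\dots\ge k_4$, the right side is at least $k_3^{r_1+r_2+r_3-\varepsilon}k_4^{r_4}\ge k_3^\beta k_4^{\sum r_i-\varepsilon-\beta}$.

Call $(r_1,\dots,r_4)$ *admissible* if all $r_i>0$, $\sum r_i>2\beta$, and one of the following holds:

- any three of the $r_i$ have sum greater than $\beta$;
- $r_1=r_2=r_3=\beta/3$.

**Lemma 3.** *For admissible $(r_i)$ there is $\varepsilon>0$ such that, for $g_i\in E_{k_i}$,*
$$\Big|\int_Mg_1g_2g_3g_4\Big|\lesssim k_4^{-\varepsilon}\prod_{i=1}^4k_i^{r_i}\|g_i\|_2 .$$

*Proof.* Normalize $\|g_i\|_2=1$. In the first case, split the factors into two pairs so that the two highest frequencies lie in different pairs. By Cauchy–Schwarz and (4), the integral is $O((k_{(3)}k_{(4)})^{\beta+\varepsilon'})$ for every $\varepsilon'>0$. Now apply (5).

In the second case, $r_4>\beta$. We may assume $k_1\ge k_2,k_3$. By (3) and (4), the integral is at most
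$$\|g_1g_4\|_2\|g_2\|_4\|g_3\|_4\lesssim k_4^{\beta+\varepsilon'}(k_2k_3)^{\beta/2}\le k_4^{\beta+\varepsilon'}(k_1k_2k_3)^{\beta/3}.$$
Take $\varepsilon'<r_4-\beta$. ∎

### Bourgain spaces

For $w=\sum w_n(t)e_n$, let
$$\|w\|_{X^{r,b}}^2=\sum_n\mu_n^{2r}\int_{\mathbb R}\langle|\tau|-\mu_n\rangle^{2b}|\widehat w_n(\tau)|^2\,d\tau .$$
The space $X^{r,b}(J)$ consists of restrictions to $J$, with the quotient norm. For $b>1/2$ we have $X^{r,b}\subset C(\mathbb R;H^r)$. Splitting according to the sign of $\tau$ gives
$$w=\sum_\pm e^{\pm itP_0}W_\pm(t),\qquad\|W_\pm\|_{H^b(\mathbb R;H^r)}\lesssim\|w\|_{X^{r,b}}.\tag{6}$$

Throughout, $b'<1/2$ is taken close enough to $1/2$ for Proposition 8 and for the finitely many applications of Proposition 5. We then fix $b>1/2$ with $\theta:=1-b-b'>0$, and put
$$\mathcal N^r=X^{r-1,-b'}.$$
Functions on $I\times M$ are extended by zero when measured in $\mathcal N^r$. Note that $L^2(I\times M)\subset\mathcal N^1$.

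Fix $\psi\in C_c^\infty(-2,2)$ with $\psi=1$ on $I$. For $0<T\le1$, the scalar estimate $\|\psi(t/T)\int_0^tF\|_{H^b}\lesssim T^\theta\|F\|_{H^{-b'}}$ is contained in [14, Lemma 2.1]. Apply it to each mode and each half-wave, using $\langle|\tau|-\mu\rangle\le\langle\tau\mp\mu\rangle$. This gives
$$\|\psi(t/T)\mathcal DF\|_{X^{r,b}}+\|\psi(t/T)\partial_t\mathcal DF\|_{X^{r-1,b}}\lesssim T^\theta\|F\|_{\mathcal N^r}.\tag{7}$$

## 3. The Picard terms in $\ell^1$ spaces

For $g:I\to L^2(M)$, let $\|g\|_A$ be the infimum of $\sum_l\|g_l\|_2$ over all representations $g(t)=\sum_le^{i\tau_lt}g_l$ on $I$, with $\tau_l\in\mathbb R$. If $b_1>1/2$, multiplying by $\psi$ and expanding in a Fourier series on $[-\pi,\pi]$ shows that
$$\|e^{i\tau t}g\|_A=\|g\|_A\lesssim\|g\|_{H^{b_1}(\mathbb R;L^2)}.\tag{8}$$
In particular, $\|g\|_A\lesssim\|g\|_{C^1(I;L^2)}$. For $r\ge0$, define $B^r\subset C(I;H^r)$ by
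$$\|u\|_{B^r}=\sum_{k\ge1}k^r\|\Pi_ku\|_A .$$
From (3), and from (6), (8) and Cauchy–Schwarz in $k$, we get
$$B^{\beta/3}\subset C(I;L^3),\qquad X^{r,b}(I)\subset B^{r'}\quad(0\le r'<r-\tfrac12).\tag{9}$$

An *atom* is a function $e^{i\tau t}g$ with $g\in E_k$ for some $k$. Every $u\in B^{\beta/3}$ is an absolutely convergent sum of atoms $e^{i\tau_lt}g_l$, $g_l\in E_{k_l}$, such that $\sum_lk_l^r\|g_l\|_2\le2\|u\|_{B^r}$ for every $r\ge0$.

**Lemma 4.** *For $g\in E_k$ and $\tau\in\mathbb R$,*
$$\|\mathcal D(e^{i\tau t}g)\|_A\lesssim k^{-1}\langle|\tau|-k\rangle^{-1}\|g\|_2 .$$

*Proof.* We have
$$\mathcal D(e^{i\tau t}g)=\frac1{2iP}\sum_\pm\pm\, e^{i\tau t}\int_0^te^{it'(\pm P-\tau)}g\,dt'.$$
If $|\pm k-\tau|\le2$, the integral is $O(\|g\|_2)$ in $C^1(I;L^2)$, and (8) applies. Otherwise
$$e^{i\tau t}\int_0^te^{it'(\pm P-\tau)}g\,dt'=\big(e^{\pm ikt}e^{\pm it(P-k)}-e^{i\tau t}\big)\,\big(i(\pm P-\tau)\big)^{-1}g .$$
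On $E_k$ we have $\|P-k\|\le1$ and $\|(\pm P-\tau)^{-1}\|\lesssim\langle|\tau|-k\rangle^{-1}$. So (8) applies again. ∎

**Proposition 5.** *Let $(r_1,r_2,r_3,1-r)$ be admissible, with $r\geq0$, and let $b'<1/2$ be close enough to $1/2$. For $w_i\in B^{r_i}\cap B^{\beta/3}$,*
$$\|\mathcal D(w_1w_2w_3)\|_{B^r}+\|w_1w_2w_3\|_{\mathcal N^r}\lesssim\prod_{i=1}^3\|w_i\|_{B^{r_i}} .$$

*Proof.* By (9), the product of the three atomic expansions converges absolutely in $C(I;L^1)$. So it suffices to treat atoms $w_i=e^{i\tau_it}g_i$ with $g_i\in E_{k_i}$ and $k_i^{r_i}\|g_i\|_2=1$. Put $\tau=\tau_1+\tau_2+\tau_3$.

Lemma 3 and duality give $\|\Pi_k(g_1g_2g_3)\|_2\lesssim k^{1-r-\varepsilon}$. By Lemma 4,
$$\|\mathcal D(w_1w_2w_3)\|_{B^r}\lesssim\sum_kk^{-\varepsilon}\langle|\tau|-k\rangle^{-1}.$$
The Fourier transform of $\mathbf 1_Ie^{i\tau t}$ at $\sigma$ is $O(\langle\sigma-\tau\rangle^{-1})$. Also $\langle|\tau|-k\rangle\lesssim\langle|\sigma|-k\rangle\langle\sigma-\tau\rangle$ and $2b'<1$. Hence
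$$\|w_1w_2w_3\|^2_{\mathcal N^r}\lesssim\sum_kk^{-2\varepsilon}\int\frac{d\sigma}{\langle|\sigma|-k\rangle^{2b'}\langle\sigma-\tau\rangle^{2}}\lesssim\sum_kk^{-2\varepsilon}\langle|\tau|-k\rangle^{-2b'}.$$
If $a,c>0$ and $a+c>1$, then $\sum_kk^{-a}\langle|\tau|-k\rangle^{-c}$ is bounded uniformly in $\tau$, by Hölder's inequality. So both sums are bounded once $2\varepsilon+2b'>1$. ∎

Define multilinear maps by $\mathcal U_1(z)=z$ and
$$\mathcal U_d(z_1,\dots,z_d)=-\mathcal D\sum_{d_1+d_2+d_3=d}\mathcal U_{d_1}\,\mathcal U_{d_2}\,\mathcal U_{d_3},$$
where the three factors take the first $d_1$, the next $d_2$ and the last $d_3$ arguments. Thus $u_d=\mathcal U_d(u_1,\dots,u_1)$. Put
$$s_d=\min\Big(s+\frac{d-1}{20},\ \frac34\Big).$$
Since $s\ge1/6$, we have $s_d=3/4$ for $d\ge13$.

**Corollary 6.** *For odd $d\le33$, the map $\mathcal U_d$ is bounded from $(B^s)^d$ to $B^{s_d}$. If $d_1+d_2+d_3=d$, the product $\mathcal U_{d_1}\mathcal U_{d_2}\mathcal U_{d_3}$ is bounded from $(B^s)^d$ to $\mathcal N^{s_d}$.*

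*Proof.* By induction and Proposition 5, it suffices to check that $(s_{d_1},s_{d_2},s_{d_3},1-s_d)$ is admissible. Recall that $\beta\le2/3$.

The first three entries are at least $\beta/3$. So either they all equal $\beta/3$, or their sum exceeds $\beta$. Any three entries including the last have sum at least $2\beta/3+1/4>\beta$.

If some $s_{d_i}=3/4$, the sum of all four entries is at least $1+2s$. Otherwise it is at least
$$3s+\frac{d-3}{20}+1-s-\frac{d-1}{20}=2s+\frac9{10}.$$
In both cases it exceeds $2\beta$, because $2\beta-2s\le4\beta/3\le8/9$. ∎

## 4. A 2-smooth space and the remainder equation

A Banach space is *2-smooth* if, for some $D$ and all $x,y$,
$$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+2D^2\|y\|^2.$$
For $2\le q<\infty$, both $L^q$ and the Schatten class $\mathfrak S^q$ are 2-smooth with $D^2=q-1$ [1]. The inequality passes to subspaces, and to $\ell^2$ sums of spaces with a common $D$.

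Fix $\eta=10^{-3}$ and $q_0=12/\eta$. For $Z\in L^3(I\times M)$ and dyadic $N,K$, define the finite-rank operators
$$T^\pm_{N,K}(Z):L^2(M)\to L^2(I\times M),\qquad g\mapsto(Q_NZ)\cdot e^{\pm itP_0}Q_Kg .$$
Put $\gamma_{N,K}=(NK)^\eta N^{-\beta/3}\min(N,K)^\beta$ and
$$\|Z\|_Y^2=\|Z\|^2_{L^3(I\times M)}+\sum_{N,K,\pm}\gamma_{N,K}^{-2}\,\|T^\pm_{N,K}(Z)\|^2_{\mathfrak S^{q_0}} .$$
Each $T^\pm_{N,K}$ is continuous from $L^3$ to $\mathfrak S^{q_0}$. So the functions of finite norm form a closed subspace of an $\ell^2$ sum of $L^3$ and Schatten classes. They therefore form a separable 2-smooth Banach space.

**Lemma 7.** *$\|Z\|_Y\lesssim\|Z\|_{B^{\beta/3}}$.*

*Proof.* It suffices to take an atom $Z=e^{i\tau t}g_0$ with $g_0\in E_j$ and $j^{\beta/3}\|g_0\|_2=1$. Its $L^3$ norm is bounded by (3). Only the dyadic $N$ with $N\le j<2N$ contributes to the sum. Parseval's identity on $[-\pi,\pi]\supset I$ and (4) give
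$$\|T^\pm_{N,K}(Z)g\|_2^2\le2\pi\sum_{K\le k<2K}\|g_0\,\Pi_kg\|_2^2\lesssim N^{-2\beta/3}\min(N,K)^{2\beta}K^{\eta/2}\|g\|_2^2 .$$
The rank is $O(K^3)$, so passing from the operator norm to $\mathfrak S^{q_0}$ costs a factor $O(K^{3/q_0})=O(K^{\eta/4})$. Thus $\gamma_{N,K}^{-1}\|T^\pm_{N,K}(Z)\|_{\mathfrak S^{q_0}}\lesssim K^{-\eta/2}$, which is square summable over dyadic $K$. ∎

Let $Y$ be the closure of $B^{\beta/3}$ in this norm. It is separable and 2-smooth. Since $\beta/3<1/4$, (9) gives
$$X^{3/4,b}(I)\subset B^{\beta/3}\subset Y\subset L^3(I\times M).\tag{10}$$

**Proposition 8.** *If $b'<1/2$ is close enough to $1/2$, then*
$$\|Z_1Z_2v\|_{\mathcal N^{3/4}}\lesssim\|Z_1\|_Y\|Z_2\|_Y\|v\|_{X^{3/4,b}} .$$

*Proof.* Let $b_1>1/2$. In (6), write $W_\pm$ as Fourier integrals in time and apply Minkowski's inequality. This gives
$$\|Q_NZ\,Q_Kw\|_{L^2(I\times M)}\lesssim\gamma_{N,K}\|Z\|_Y\|w\|_{X^{0,b_1}} .$$
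Next, (3) implies $\|Q_N\|_{L^2\to L^\infty}\lesssim N^{3/2}\le N^2\gamma_{N,K}$. Using (6) and $H^{1/3}(\mathbb R;L^2)\subset L^6(\mathbb R;L^2)$, we obtain
$$\|Q_NZ\,Q_Kw\|_{L^2(I\times M)}\le\|Q_NZ\|_{L^3_tL^\infty_x}\|w\|_{L^6_tL^2_x}\lesssim N^2\gamma_{N,K}\|Z\|_Y\|w\|_{X^{0,1/3}} .$$
Interpolate in $w$, with weight $\eta/2$ on the second bound and $b_1$ close to $1/2$. For $b'>1/2-\eta/12$ this yields
$$\|Q_NZ\,Q_Kw\|_{L^2(I\times M)}\lesssim(NK)^{2\eta}N^{-\beta/3}\min(N,K)^\beta\|Z\|_Y\|Q_Kw\|_{X^{0,b'}} .\tag{11}$$

By density and (10), we may assume $Z_1,Z_2\in B^{\beta/3}$. By duality, it suffices to bound $\int_{I\times M}Z_1Z_2vw$, where $w$ is a finite sum of eigenfunctions with Schwartz coefficients and
$$\|Z_1\|_Y=\|Z_2\|_Y=\|v\|_{X^{3/4,b}}=\|w\|_{X^{1/4,b'}}=1 .$$
The dyadic expansions of $Z_1,Z_2,v$ converge in $B^{\beta/3}$, hence in $L^3$. So we may expand the integral into the terms
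$$\int_{I\times M}Q_{N_1}Z_1\,Q_{N_2}Z_2\,Q_{N_3}v\,Q_{N_4}w .$$
At least one of the pairings $(13)(24)$ and $(14)(23)$ separates the two highest frequencies. Apply Cauchy–Schwarz with that pairing, and then (11). The term is bounded by a constant times
$$N_{(1)}^{8\eta}\,(N_{(3)}N_{(4)})^\beta\,N_1^{-\beta/3}N_2^{-\beta/3}N_3^{-3/4}N_4^{-1/4}.$$
The exponents $(\beta/3,\beta/3,3/4,1/4)$ satisfy the hypotheses of (5) with $\varepsilon=1/36$. So the term is $O(N_{(1)}^{8\eta-1/36})$, which is summable over the four dyadic parameters. ∎

Suppose that the Picard terms $u_1,\dots,u_{11}$ of a datum lie in $L^3(I\times M)$. Put
$$Z=u_1+u_3+\dots+u_{11},\qquad G=\sum_{\substack{d_1,d_2,d_3\le11\\ d_1+d_2+d_3\ge13}}u_{d_1}u_{d_2}u_{d_3}.\tag{12}$$
By (2), $Z=u_1-\mathcal D(Z^3-G)$. Hence $u=Z+v$ solves (1) if and only if
$$v=\mathcal D\big(Z+v-[(Z+v)^3-Z^3]-G\big).\tag{13}$$

**Proposition 9.** *Let $Z,G$ be real, with $\|Z\|_Y+\|G\|_{\mathcal N^{3/4}}\le R$ and $R\ge1$. Let $T=c_0R^{-2/\theta}$, where $c_0>0$ is a small constant. Then (13) has a unique solution $v\in X^{3/4,b}([-T,T])$. On this ball of pairs $(Z,G)$, the solution is Lipschitz in $(Z,G)$, both in $X^{3/4,b}([-T,T])$ and as $(v,\partial_tv)\in C([-T,T];\mathcal H^{3/4})$.*

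*Proof.* Let $F(Z,G,v)$ be the argument of $\mathcal D$ in (13), extended by zero outside $I$. We have
$$(Z+v)^3-Z^3=(3Z^2+3Zv+v^2)\,v.$$
Let $v$ range over the unit ball of $X^{3/4,b}$. By Proposition 8 and (10), $F$ is $O(R^2)$ in $\mathcal N^{3/4}$, and is Lipschitz in $(Z,G,v)$ with constant $O(R^2)$.

By (7), for small $c_0$ the map $v\mapsto\psi(t/T)\mathcal DF(Z,G,v)$ preserves the real unit ball and has Lipschitz constant at most $1/2$. This gives existence and Lipschitz dependence. The claim about $\partial_tv$ follows from the second term in (7).

For uniqueness, let $v,v'$ be any two solutions on $J=[-T,T]$. Extend them to elements of $X^{3/4,b}$, and put $u=Z+v$, $u'=Z+v'$. By Proposition 8, the operator
$$\mathcal Lw=\mathbf 1_I(1-u^2-uu'-u'^2)w$$
is bounded from $X^{3/4,b}$ to $\mathcal N^{3/4}$.

Suppose that $w=v-v'$ vanishes between $0$ and $t_0\in J$; the case $t_0=0$ is allowed. Then on $J$, $w$ is the Duhamel integral of $\mathcal Lw$ started at $t_0$. Let $J'=J\cap[t_0-T',t_0+T']$. Apply the time translate of (7) to an arbitrary extension of $w|_{J'}$. This gives
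$$\|w\|_{X^{3/4,b}(J')}\le C\,T'^{\,\theta}\|w\|_{X^{3/4,b}(J')},$$
with $C$ independent of $t_0$. So $w=0$ on $J'$ for a fixed small $T'$, and finitely many steps cover $J$. ∎

## 5. Proof of Theorem 1

Let $(W_m)$ be a martingale with $W_0=0$ in a separable 2-smooth space. For $p\ge2$,
$$\Big\|\sup_m\|W_m\|\Big\|_{L^p(\Omega)}\le Cp\Big(\sum_m\big\|\,\|W_m-W_{m-1}\|\,\big\|^2_{L^p(\Omega)}\Big)^{1/2},\tag{14}$$
where $C$ depends only on $D$. This follows from Pinelis's inequality [17, Theorem 4.1]. That inequality bounds the left side by a constant times $p\|d^*\|_p+\sqrt p\,D\|\sigma\|_p$, where $d^*$ is the supremum of the norms of the increments and $\sigma$ is the conditional square function. Both $\|d^*\|_p$ and $\|\sigma\|_p$ are at most the square root in (14).

**Lemma 10.** *Let $E$ be a separable 2-smooth space and let $U:\mathbb N^d\to E$ be bounded. Let $\xi_j$ be independent centered real random variables with $\sum\mathbb E\xi_j^2<\infty$. Put*
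$$W_m=\sum_{j_1,\dots,j_d\le m}\xi_{j_1}\cdots\xi_{j_d}\,U(j_1,\dots,j_d),\qquad W^*=\sup_m\|W_m\|.$$

*(a) $\mathbb P(W^*>\Lambda^{d+1})\le C/\Lambda$ for $\Lambda\ge1$.*

*(b) If a uniformly bounded sequence of kernels $U^\nu$ tends to $0$ pointwise, the corresponding $W^*$ tend to $0$ in probability.*

*(c) $W_m$ converges almost surely in $E$.*

*(d) If $\|\xi_j\|_{L^p}\le\sqrt p\,a_j$ for all $p\ge2$, with $(a_j)\in\ell^2$, then $\|W^*\|_{L^p}\le Cp^{3d/2}$.*

*Proof.* Suppose first that $U$ vanishes unless its indices are distinct. We claim that
$$\|W^*\|_{L^p}\le C_d\,p^d\Big(\sum_{\mathbf j}\|U(\mathbf j)\|^2\prod_{i=1}^d\|\xi_{j_i}\|^2_{L^p}\Big)^{1/2}.\tag{15}$$
Splitting into $d!$ parts, we may assume that $U$ is supported on $j_1<\dots<j_d$. Then $W_m$ is a martingale. Its $m$-th increment is $\xi_m$ times a sum of the same type, of degree $d-1$, in $\xi_1,\dots,\xi_{m-1}$. So (15) follows from (14), independence and induction.

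In general, equality of indices determines a partition of $\{1,\dots,d\}$, and it suffices to treat one partition. Let its blocks with at least two elements have sizes $n_1,\dots,n_a$, where $a=0$ is allowed. Its contribution to $W_m$ is
$$\sum_{\substack{i_1,\dots,i_a\le m\\ \text{distinct}}}\xi_{i_1}^{n_1}\cdots\xi_{i_a}^{n_a}\,W_m^{\mathbf i}.\tag{16}$$
Here $W^{\mathbf i}_m$ is a sum over distinct indices, possibly of degree zero, that does not involve $\xi_{i_1},\dots,\xi_{i_a}$.

The event $\Omega_\Lambda=\{\sup_j|\xi_j|\le\Lambda\}$ has complement of probability $O(\Lambda^{-2})$. On $\Omega_\Lambda$, the norm of (16) is at most $\Lambda^dH$ for every $m$, where
$$H=\sum_{\mathbf i}\xi_{i_1}^2\cdots\xi_{i_a}^2\,(W^{\mathbf i})^*.$$
By independence and (15),
$$\mathbb EH\le\sum_{\mathbf i}\mathbb E\xi_{i_1}^2\cdots\mathbb E\xi_{i_a}^2\,\|(W^{\mathbf i})^*\|_{L^2}<\infty .$$
Markov's inequality gives (a).

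In the situation of (b), (15) and dominated convergence give $\mathbb EH\to0$. Since $\Lambda$ is arbitrary, (b) follows.

Apply (b) to $U^\nu=U\mathbf 1_{\max_i j_i>\nu}$. It shows that $\sup_{m\ge\nu}\|W_m-W_\nu\|\to0$ in probability. So $(W_m)$ is almost surely Cauchy, which is (c).

For (d), apply Minkowski's inequality and independence to (16). Use (15) and the bound $\|\xi_i^n\|_{L^p}\le(np)^{n/2}a_i^n$, which is summable in $i$ for $n\ge2$. ∎

*Proof of Theorem 1.* Write $f^\omega=\sum_j\xi_j\varphi_j$, where
$$\varphi_{2n-1}=(\mu_n^{-s}e_n,0),\qquad\varphi_{2n}=(0,\mu_n^{1-s}e_n),$$
$$\xi_{2n-1}=\mu_n^s\langle f_1,e_n\rangle h_n,\qquad\xi_{2n}=\mu_n^{s-1}\langle f_2,e_n\rangle l_n .$$
Then $\sum\mathbb E\xi_j^2\lesssim\|f\|^2_{\mathcal H^s}$. Each $z_j=S(t)\varphi_j$ is a sum of two atoms, and $\|z_j\|_{B^s}\le1$.

Let $u_{d,m}$, $F_{d,m}$, $Z_m$ and $G_m$ be the objects (2) and (12) for the datum $f^\omega_m$. Then
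$$u_{d,m}=\sum_{j_1,\dots,j_d\le2m}\xi_{j_1}\cdots\xi_{j_d}\,\mathcal U_d(z_{j_1},\dots,z_{j_d}),$$
and the triple products have analogous expansions. By Corollary 6 and Lemma 7, the kernel of $u_{d,m}$ is bounded in $Y$. The kernel of a triple product of total degree $d$ is bounded in the Hilbert space $\mathcal N^{s_d}$. Lemma 10 shows that, almost surely,

- $u_{d,m}$ converges in $Y$ for $d\le11$;
- $F_{d,m}$ converges in $\mathcal N^s$ for $3\le d\le11$;
- $G_m$ converges in $\mathcal N^{3/4}$.

Since $Y\subset L^3$, the triple products also converge in $L^1$. So the limits are the objects $u_d$, $F_d$, $G$ defined by (2) and (12) for $f^\omega$. Moreover, $f^\omega_m\to f^\omega$ in $\mathcal H^s$ almost surely. Together with (7), this gives $(Z_m,\partial_tZ_m)\to(Z,\partial_tZ)$ in $C(I;\mathcal H^s)$.

Set
$$R_\omega=1+\sup_m\big(\|Z_m\|_Y+\|G_m\|_{\mathcal N^{3/4}}\big),\qquad T_\omega=c_0R_\omega^{-2/\theta}.$$
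Proposition 9 gives the unique remainder $v$ for $(Z,G)$ on $J_\omega$. This proves part 1. It also gives remainders $v_m$ for $(Z_m,G_m)$, which converge to $v$ in the norms stated there.

We check that $Z_m+v_m=u^{(m)}$. Since $H^1\subset L^6$, each $u_{d,m}$ lies in $C(I;H^1)$. Hence $u^{(m)}-Z_m$ is $\mathcal D$ applied to a function in $C(I;L^2)$, and by (7) it lies in $X^{1,b}(I)$. It solves (13), so it equals $v_m$ by uniqueness. This proves the almost sure convergence in part 2.

Replacing $f^\omega$ by $\chi(P/\nu)f^\omega$ multiplies each kernel by a uniformly bounded factor that tends to $1$ pointwise. By Lemma 10(b), the corresponding $u_d$, $F_d$ and $G$ converge in probability to those of $f^\omega$. With probability tending to $1$, the corresponding pair $(Z,G)$ lies in the ball of radius $R_\omega$. The same argument then gives the rest of part 2.

Lemma 10(a) gives $\mathbb P(R_\omega>R)\le CR^{-1/34}$. In the subgaussian case, Lemma 10(d) gives $\|R_\omega\|_{L^p}\le Cp^{50}$ for all $p\ge2$, so $\mathbb P(R_\omega>R)\le C\exp(-cR^{1/50})$. This proves part 3. ∎

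## 6. Proof of Theorem 2

Let $M=S^3\subset\mathbb C^2$, with volume normalized to $1$. Now $\beta=1/2$. The space $E_k$ consists of the spherical harmonics of degree $k-1$, and $P=k$ on it.

### Small data that produce a force

**Lemma 11.** *There are $\kappa>0$, integers $N_L\to\infty$, and real spherical harmonics $\Phi_L,\Psi_L$ of degrees $N_L,2N_L$ with the following properties. Both $\Phi_L$ and $\Psi_L$ tend to $0$ in $H^r$ for every $r<1/6$. Moreover, for $z_L=\cos(tP)(p\Phi_L+q\Psi_L)$,*
$$\mathcal D(z_L^3)\longrightarrow\kappa p^2q\,\mathcal D(\cos t)\quad\text{in }B^{1/3}\text{ as }L\to\infty,$$
*locally uniformly in $(p,q)\in\mathbb R^2$.*

*Proof.* We use the following elementary fact twice. If a sequence is bounded in $B^{2/5}$ and each of its projections $\Pi_k$ converges in the norm $A$, then it converges in $B^{1/3}$ to an element of $B^{2/5}$.

Choose an equidistributed sequence $(\zeta_l)$ in $S^3$ such that the circles $\Gamma_l=\{e^{i\alpha}\zeta_l:\alpha\in\mathbb R\}$ are pairwise disjoint. Almost every sequence of independent uniform points has these properties. Let $\sigma_l$ be the uniform probability measure on $\Gamma_l$, and put $\nu_L=L^{-1}\sum_{l\le L}\sigma_l$. Then $\nu_L\rightharpoonup dx$.

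*Step 1: $L$ fixed and $N\to\infty$.* Put
$$w_N(x)=\sum_{l\le L}(x\cdot\bar\zeta_l)^N,\qquad\phi_N=(N/L)^{1/3}\operatorname{Re}w_N .$$
The polynomial $w_N$ is holomorphic and homogeneous, so $\phi_N\in E_{N+1}$. Since $|x\cdot\bar\zeta_l|^2$ is uniformly distributed on $[0,1]$,
$$\int_{S^3}|x\cdot\bar\zeta_l|^{2a}\,dx=\frac1{a+1}\qquad(a\ge0).\tag{17}$$
Thus $\|\phi_N\|_2\le C_LN^{-1/6}$, and the free wave
$$z=p\cos((N+1)t)\,\phi_N+q\cos((2N+1)t)\,\phi_{2N}$$
is bounded in $B^{1/6}$ uniformly in $N$. The exponents $(1/6,1/6,1/6,3/5)$ are admissible. By Proposition 5, $\mathcal D(z^3)$ is bounded in $B^{2/5}$ uniformly in $N$.

The circle action $x\mapsto e^{i\alpha}x$ commutes with $\Pi_k$. Under it, $E_k$ contains only frequencies of modulus less than $k$, while $\phi_N$ has frequencies $\pm N$. So for $N\ge k$, only the invariant part of $z^3$ contributes to $\Pi_k(z^3)$. This part comes from $\phi_N^2\phi_{2N}$ alone, and
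$$\Pi_k(z^3)=3p^2q\,\cos^2((N+1)t)\cos((2N+1)t)\;\frac{2^{1/3}N}{4L}\,\Pi_k\operatorname{Re}\big(w_N^2\,\overline{w_{2N}}\big).$$

For $l\ne l'$ we have $\sup_x|x\cdot\bar\zeta_l|\,|x\cdot\bar\zeta_{l'}|<1$. So the terms of $w_N^2\overline{w_{2N}}$ that involve different circles are exponentially small in $N$. The other terms are $|x\cdot\bar\zeta_l|^{4N}$. They concentrate on $\Gamma_l$, and (17) gives $N|x\cdot\bar\zeta_l|^{4N}dx\rightharpoonup\frac12\sigma_l$.

The time factor equals
$$\tfrac14\cos t+\tfrac12\cos((2N+1)t)+\tfrac14\cos((4N+3)t).$$
For fixed $k$, Lemma 4 shows that the last two terms contribute $O(1/N)$ to $\Pi_k\mathcal D(z^3)$ in the norm $A$. Since $E_k$ is finite-dimensional, the fact stated at the start gives
$$\mathcal D(z^3)\to\kappa p^2q\,\mathcal D(\nu_L\cos t)\quad\text{in }B^{1/3},\qquad\kappa=\frac{3\cdot2^{1/3}}{32},\tag{18}$$
and the limit lies in $B^{2/5}$.

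*Step 2: $L\to\infty$.* The case $L=1$ shows that $\mathcal D(\sigma_1\cos t)\in B^{2/5}$. By unitary symmetry, all the $\mathcal D(\sigma_l\cos t)$ have the same norm. So $\mathcal D(\nu_L\cos t)$ is bounded in $B^{2/5}$. Since $\nu_L\rightharpoonup dx$, it converges to $\mathcal D(\cos t)$ in $B^{1/3}$.

Both sides of (18) are cubic polynomials in $(p,q)$, so (18) holds coefficient by coefficient. Choose $N_L\ge L$ so large that each coefficient is within $1/L$ of its limit, and that $\Phi_L=\phi_{N_L}$ and $\Psi_L=\phi_{2N_L}$ have $H^{1/6-1/L}$ norms at most $1/L$. ∎

### The limiting equation

For real $g\in C^\infty(S^3)$ and $c\in\mathbb R$, let $V_{g,c}$ solve
$$(\partial_t^2-\Delta)V+V^3=-c\cos t,\qquad(V,\partial_tV)|_{t=0}=(g,0).$$
The equation is defocusing and energy-subcritical. By the standard energy estimates, $V_{g,c}$ is global and smooth, and it depends continuously on $(g,c)$ in the $C^\infty$ topologies. Note that $V_{g,0}$ is the solution of (1) with data $(g,0)$.

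**Proposition 12.** *For fixed $g,p,q$, as $L\to\infty$,*
$$V_{g+p\Phi_L+q\Psi_L,\,0}\longrightarrow V_{g,\,\kappa p^2q}\quad\text{in }C(I;L^2).$$

*Proof.* Put $c=\kappa p^2q$, $V=V_{g,c}$ and $z=z_L$. Write the left side as $V+z+\rho$. Define $\mathcal Kw=\mathcal D((1-3V^2)w)$. Subtracting the two Duhamel formulas gives
$$(1-\mathcal K)\rho=\mathcal D(c\cos t-z^3)+\mathcal Kz-\mathcal D\big(3V(z+\rho)^2+(3z^2+3z\rho+\rho^2)\rho\big).\tag{19}$$

On $C(I;L^2)$, $\mathcal K$ is a Volterra operator with $\|\mathcal K^n\|\le C^n/n!$, so $1-\mathcal K$ is invertible there. By (7) and (9), $\mathcal K$ maps $C(I;L^2)$ boundedly into $B^{1/3}$. Therefore $(1-\mathcal K)^{-1}=1+\mathcal K(1-\mathcal K)^{-1}$ is bounded on $B^{1/3}$.

By Lemma 11, $\|z\|_{B^{1/8}}\to0$, and the first two terms on the right of (19) tend to $0$ in $B^{1/3}$. Every monomial in the last term contains a factor $V$ or $\rho$. Place that factor in $B^{1/3}$ and the other two in $B^{1/8}$. The exponents $(1/8,1/8,1/3,2/3)$ are admissible, so Proposition 5 gives
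$$\|\rho\|_{B^{1/3}}\le\varepsilon_L+C\big(1+\|\rho\|_{B^{1/3}}\big)\big(\varepsilon_L+\|\rho\|_{B^{1/3}}\big)^2,\qquad0<\varepsilon_L\to0.\tag{20}$$

Now replace $(p,q)$ by $(\lambda p,\lambda q)$ with $0\le\lambda\le1$. The constants $C$ and $\varepsilon_L$ can be chosen independent of $\lambda$. For fixed $L$, the smooth function $\rho$ depends continuously on $\lambda$ in $B^{1/3}$, and it vanishes at $\lambda=0$. For large $L$, (20) excludes $\|\rho\|_{B^{1/3}}=2\varepsilon_L$. Hence $\|\rho\|_{B^{1/3}}<2\varepsilon_L$ at $\lambda=1$. Since $z\to0$ in $C(I;L^2)$, the proposition follows. ∎

**Lemma 13.** *For fixed $g$ and $T>0$, $\ \sup_{0\le t\le T}|\int V_{g,c}(t)\,dx|\to\infty$ as $|c|\to\infty$.*

*Proof.* We have
$$V(t)=\cos(t\sqrt{-\Delta})g-c(1-\cos t)-\int_0^t\frac{\sin((t-t')\sqrt{-\Delta})}{\sqrt{-\Delta}}V(t')^3\,dt'.$$
Put $t_c=\varepsilon|c|^{-1/3}$ and $a=|c|t_c^2=\varepsilon^2|c|^{1/3}$. Suppose that $\|V\|_{H^2}\le a$ on $[0,t]$, where $t\le t_c$. Since $H^2$ is an algebra, the integral term has $H^2$ norm at most $Ct_c^2a^3=C\varepsilon^6a$.

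Fix $\varepsilon$ with $C\varepsilon^6\le1/16$. Take $|c|$ so large that $\|g\|_{H^2}\le a/16$ and $t_c\le\min(T,1)$. Then $\|V(t)\|_{H^2}\le5a/8$. By continuity, these bounds hold on all of $[0,t_c]$. Consequently
$$\Big|\int V(t_c)\,dx\Big|\ge|c|(1-\cos t_c)-\frac a8\ge\frac a4,$$
and $a\to\infty$. ∎

### Construction of the datum

Let $p_1,q_1,p_2,q_2,\dots$ be independent copies of $h_1$. Write
$$\mathcal M_j(u)=\sup_{0\le t\le1/j}\Big|\int u(t)\,dx\Big|.$$
We choose deterministic numbers $A_j>0$ and $L_j$ inductively. They define the random smooth functions
$$g_0=0,\qquad g_j'=g_{j-1}+A_jp_j\Phi_{L_j},\qquad g_j=g_j'+A_jq_j\Psi_{L_j}.$$
Let $U_j$ and $U_j'$ be the solutions of (1) with data $(g_j,0)$ and $(g_j',0)$.

Suppose that the first $j-1$ choices have been made. Almost surely $p_j^2q_j\ne0$. Apply Lemma 13 for each $\omega$, and recall that almost sure convergence implies convergence in probability. We can therefore choose $A_j$ so large that $V_j:=V_{g_{j-1},\,\kappa A_j^3p_j^2q_j}$ satisfies
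$$\mathbb P\big(\mathcal M_j(V_j)<j+2\big)\le2^{-j}.$$

Next apply Proposition 12 for each $\omega$, with $(p,q)=(A_jp_j,A_jq_j)$ and with $(p,q)=(A_jp_j,0)$. For all sufficiently large $L_j$,
$$\mathbb P\Big(\|U_j-V_j\|_{C(I;L^2)}+\|U_j'-U_{j-1}\|_{C(I;L^2)}>1\Big)\le2^{-j}.$$
By Lemma 11, we may also require that $\Phi_{L_j}$ and $\Psi_{L_j}$ are nonzero, that $N_{L_j}>2N_{L_{j-1}}$ when $j\geq2$, and that
$$A_j\big(\|\Phi_{L_j}\|_{H^{1/6-1/j}}+\|\Psi_{L_j}\|_{H^{1/6-1/j}}\big)\le2^{-j}.$$
This completes the induction. By the Borel–Cantelli lemma, almost surely
$$\mathcal M_j(U_j)\ge j\quad\text{and}\quad\mathcal M_j(U'_{j+1})\ge j\qquad\text{for all large }j.\tag{21}$$

Set
$$f_1=\sum_jA_j(\Phi_{L_j}+\Psi_{L_j}),$$
which lies in $H^s$ for every $s<1/6$. The harmonics $\Phi_{L_1},\Psi_{L_1},\Phi_{L_2},\dots$ have strictly increasing degrees. Normalize them and complete them to a real orthonormal eigenbasis, ordered by eigenvalue.

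The variables $h_n$ attached to these harmonics have the same joint law as $p_1,q_1,p_2,\dots$, so we may identify the two sequences. After its initial zeros, the sequence $(u^{(m)})$ then runs through $U_1',U_1,U_2',U_2,\dots$, each repeated finitely many times. Theorem 2 follows from (21). ∎

## References

1. K. Ball, E. Carlen, E. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115 (1994).
2. I. Bejenaru, T. Tao, *Sharp well-posedness and ill-posedness results for a quadratic non-linear Schrödinger equation*, J. Funct. Anal. 233 (2006).
3. Á. Bényi, T. Oh, O. Pocovnicu, *Higher order expansions for the probabilistic local Cauchy theory of the cubic nonlinear Schrödinger equation on $\mathbb R^3$*, Trans. Amer. Math. Soc. Ser. B 6 (2019).
4. M. Blair, H. Smith, C. Sogge, *On multilinear spectral cluster estimates for manifolds with boundary*, Math. Res. Lett. 15 (2008); arXiv:math/0611443.
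5. J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).
6. B. Bringmann, Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation*, Invent. Math. 236 (2024).
7. N. Burq, P. Gérard, N. Tzvetkov, *Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schrödinger equations*, Ann. Sci. Éc. Norm. Supér. 38 (2005).
8. N. Burq, G. Lebeau, *Injections de Sobolev probabilistes et applications*, Ann. Sci. Éc. Norm. Supér. 46 (2013).
9. N. Burq, N. Tzvetkov, *Random data Cauchy theory for supercritical wave equations I: local theory*, Invent. Math. 173 (2008); arXiv:0707.1447.
10. N. Burq, N. Tzvetkov, *Probabilistic well-posedness for the cubic wave equation*, J. Eur. Math. Soc. 16 (2014).
11. Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).
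12. A.-S. de Suzzoni, *Consequences of the choice of a particular basis of $L^2(S^3)$ for the cubic wave equation on the sphere and the Euclidian space*, arXiv:1207.2384.
13. J. Duan, J. Huang, Y. Li, W. Yan, *Random data Cauchy problem for the wave equation on compact manifold*, arXiv:1708.00773.
14. J. Ginibre, Y. Tsutsumi, G. Velo, *On the Cauchy problem for the Zakharov system*, J. Funct. Anal. 151 (1997).
15. T. Oh, O. Pocovnicu, N. Tzvetkov, *Probabilistic local Cauchy theory of the cubic nonlinear wave equation in negative Sobolev spaces*, Ann. Inst. Fourier 72 (2022).
16. T. Oh, N. Tzvetkov, *On probabilistic ill-posedness*, arXiv:2607.07628.
17. I. Pinelis, *Optimum bounds for the distributions of martingales in Banach spaces*, Ann. Probab. 22 (1994).
18. W. Ruffenach, N. Tzvetkov, *Numerical study of probabilistic well-posedness of one dimensional fractional nonlinear wave equations*, arXiv:2604.05938.
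19. H. Smith, C. Sogge, *On the $L^p$ norm of spectral clusters for compact manifolds with boundary*, Acta Math. 198 (2007).
20. C. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988).
21. C. Sun, N. Tzvetkov, *Concerning the pathological set in the context of probabilistic well-posedness*, C. R. Math. 358 (2020).
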